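\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\sd}{\sigma^+_{\rm diff}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{ass}{Assumptions}[section]

\begin{document}

\title{Diffusion exponents and spectral type\\ of random Schr\"odinger operators}
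\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Anderson-type operators $H$ on $\ell^2(\bbZ^d)$ and the second moment of position $M_2(T)$ of a state $f(H)\delta_0$, averaged over the disorder and over times of order $T$. Scaling theory assigns the growth law $T^{2/d}$ to the mobility edge. We show that this law is a threshold for the spectral type, in every dimension and at every energy and disorder strength. If the diffusion exponent satisfies
$$
\sd:=\limsup_{T\to\infty}\frac{\log M_2(T)}{\log T}<\frac2d ,
$$
then the state lies in the pure-point subspace and its low moments are dynamically localized. If $\sd=0$, this holds for every moment of order less than two. If $M_2(T)=O(T^{2/d})$, the spectral measure is singular and, with positive probability, has a component of Hausdorff dimension less than one. Absolutely continuous spectrum forces the transience condition $\int_1^\infty M_2(T)^{-d/2}\,dT<\infty$. This last result holds for every non-degenerate single-site law, including Bernoulli laws, and it comes with an extension of Guarneri's bound to return probabilities that decay faster than $1/t$. The results are applied to the Anderson model, to Bernoulli chains with long-range hopping, and to correlated Gaussian potentials.
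\end{abstract}

\noindent Key-Words: Random Schr\"odinger operators, diffusion exponents, dynamical localization, Guarneri bound, return probability, singular potentials.

\section{Introduction}

A disordered solid can be called an insulator or a metal on the basis of its spectral type, or on the basis of the spreading of wave packets. The two descriptions are not equivalent. Del Rio, Jitomirskaya, Last and Simon \cite{dRJLS} showed that exponentially decaying eigenfunctions are compatible with almost ballistic motion. This led Barbaroux, Fischer and M\"uller \cite{BFM} to study the diffusion exponent $\sd$ directly. They derived $\sd=0$ from a variable-energy multi-scale analysis, and $\sd<1$ from a fixed-energy one. Multi-scale analysis was soon shown to give dynamical localization in expectation \cite{DS,GK1}.

We ask the converse question: what does the rate of spreading say about the spectrum and about localization? Two general answers are known. The first is the bound of Guarneri, Combes and Last \cite{Gu,Co,La}. If the spectral measure of a state is $\alpha$-continuous, then the state spreads at least like $t^{\alpha/d}$. Thus $\sd<2/d$ excludes absolutely continuous spectrum, and $\sd=0$ forces zero-dimensional spectral measures. For general operators little more can be said. The exponent $1/d$ cannot be improved \cite{BS}, and the Fibonacci operator, whose spectrum is singular continuous, has arbitrarily small transport exponents at large coupling \cite{DT}.

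The second answer uses the randomness. Germinet and Klein \cite{GK2} proved that, given a Wegner estimate, sufficiently slow growth of a moment of position implies exponential dynamical localization. The order of this moment must be large compared with $d$, so their theorem does not apply to the diffusion exponent.

The question has gained weight from recent preprints on the Anderson model with uniformly distributed potential. They report pure-point spectrum for $d=2$ \cite{OA2}, absolutely continuous spectrum at weak disorder for $d\ge3$ \cite{OA1}, and diffusion in the latter regime for $d=3$ \cite{Gao}. For $d\geq3$ nothing comparable is available at intermediate disorder. There, scaling theory \cite{Th,We,AALR} predicts that the relevant quantity is the Thouless number $R(t)^d/t$, where $R(t)$ is the radius of the wave packet. It should tend to zero in the insulator, to infinity in the metal, and remain of order one at the mobility edge. The critical diffusion exponent is then $2/d$, in agreement with simulations \cite{OK}, and critical spectral measures are expected to be fractal \cite{CKL}.

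Our main goal is to prove implications of this kind with no assumption on the energy or on the strength of the disorder. Below the exponent $2/d$ the spectrum is pure point, and a vanishing diffusion exponent implies dynamical localization for every moment of order less than two (Theorem~\ref{thm:sub}). At the critical rate the spectral measure loses dimension, by an amount at least proportional to the inverse Thouless number (Theorem~\ref{thm:crit}). Absolutely continuous spectrum requires $\int^\infty R(t)^{-d}dt<\infty$, which is P\'olya's condition for the transience of a random walk (Theorem~\ref{thm:ac}). Each result needs only one moment of position, of arbitrarily small order. We do not prove the further prediction that absolutely continuous spectrum implies $\sd=1$, and we treat lattice operators only.

The first theorem rests on Minami's estimate \cite{Mi}, which Klein and Molchanov \cite{KM} used to show that localized eigenvalues are simple. We use it before any eigenfunction is known to exist. A continuous spectral measure must split at infinitely many scales. If transport is slow, each splitting produces two nearly degenerate states in a small box, and this is unlikely.

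The other two theorems rest on a lower bound for the fluctuations of the diagonal Green function. Changing the potential at a site $y$ changes $G_{00}$ by a multiple of $G_{0y}^2$. If the wave is confined to a small region, these changes cannot all be small. Sums of $|G_{0y}|^4$ are used in \cite{BDH,OA1} to bound fluctuations from above. We need the opposite inequality, separately at each energy resolution. We obtain it, as in the Cram\'er--Rao inequality, by testing against the divergence of a vector field on the space of potentials. The norm of this divergence is computed by the identity familiar from Malliavin calculus \cite{Nu} and is then controlled by Ward identities. A different link between absolutely continuous spectrum and two-site Green functions, based on cyclicity, can be found in \cite{JLW}.

Section~\ref{S2} contains the assumptions and the three theorems. Section~\ref{S3} applies them to three models. The proofs are in Section~\ref{S4}, apart from two deterministic lemmas on Borel transforms, which are in the Appendix.

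\section{Main results}\label{S2}

We write $|x|$ for the maximum norm on $\bbZ^d$ and $|X|$ for the corresponding multiplication operator. We study the self-adjoint random operator
$$
H=H_0+U+V\qquad\text{on }\ell^2(\bbZ^d).
$$

\begin{ass}\label{ass}
~
\begin{itemize}
\item[i)] $H_0$ is convolution with a real, even function $h\in\ell^1(\bbZ^d)$.
\item[ii)] The $V_x$, $x\in\bbZ^d$, are independent real random variables with a common law $\nu$ that is not a point mass.
\item[iii)] $(U_x)_{x\in\bbZ^d}$ is a stationary real random field, independent of $V$.
\end{itemize}
\end{ass}

These assumptions are in force throughout. No mixing is required of $U$. The first two theorems need some regularity of $\nu$.

\medskip\noindent\textbf{Regularity Assumptions}
\begin{itemize}
\item[(R1)] $\nu$ has a bounded Lebesgue density $\rho$.
\item[(R2)] $\nu$ has a bounded and lower semicontinuous Lebesgue density $\rho$.
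\end{itemize}
Uniform and Gaussian laws satisfy (R2).

\begin{defi}
Let $f:\bbR\to[0,1]$ be a non-random Borel function and let $\psi:=f(H)\delta_0$. For a non-negative multiplication operator $W$, the Ces\`aro mean is
$$
\la\la W\ra\ra_{T,\psi}:=\frac1T\int_0^T\|W^{1/2}\e^{-\ii tH}\psi\|^2\,dt .
$$
For $p>0$, the averaged moment of order $p$ is
$$
M_p(T):=\frac2T\int_0^\infty\e^{-2t/T}\,\bbE\|(1+|X|)^{p/2}\e^{-\ii tH}\psi\|^2\,dt\in[0,\infty],
$$
and $\sd(\psi):=\limsup_{T\to\infty}\log M_2(T)/\log T$. We denote by $\mu$ the spectral measure of $\delta_0$, and by
$$
d_\mu(\lambda):=\liminf_{r\downarrow0}\frac{\log\mu([\lambda-r,\lambda+r])}{\log r}
$$
its lower local dimension.
\end{defi}

\begin{rem}
The exponential time average dominates a multiple of the Ces\`aro mean, and it is a mixture of Ces\`aro means with weight $4tT^{-2}\e^{-2t/T}dt$. Hence $\sd$ is the exponent of \cite{BFM}. We also recall that $d_\mu\le1$ holds $\mu$-almost everywhere, and that the set $\{d_\mu\le\alpha\}$ has Hausdorff dimension at most $\alpha$.
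\end{rem}

\begin{thm}\label{thm:sub} (Subcritical transport implies localization).\\
Assume (R1), and let $f$ have bounded support. Suppose that, for some $p>0$ and some $0<\beta<1/d$,
\begin{equation}\label{slow}
M_p(T)\le C\,T^{\beta p}\qquad(T\ge1).
\end{equation}
Then, almost surely, the spectral measures of $H$ are pure point on $\{f>0\}$. If moreover $\beta p<1$, which can always be arranged by lowering $p$, then
\begin{equation}\label{dynloc}
\bbE\Big(\sup_{T\ge1}\,\la\la|X|^s\ra\ra_{T,\psi}\Big)<\infty
\qquad\text{for all }\ 0<s<s_0:=\frac{p\,(1-\beta d)}{1+\beta p}.
\end{equation}
In particular, $\sd(\psi)<2/d$ implies pure-point spectrum on $\{f>0\}$, and $\sd(\psi)=0$ implies \eqref{dynloc} for all $s<2$.
\end{thm}

\begin{rem}
The following heuristic, which we do not prove, suggests that $s_0$ is optimal under Assumptions~\ref{ass}. Let $h(x)\sim|x|^{-d-a}$ with $0<a<p$, and let the disorder be large. A state finds a resonant partner at a distance of order $r$ with probability $r^{-a}$, and reaches it in time $r^{d+a}$. Then $\beta p=(p-a)/(d+a)$, and the moments stay bounded exactly for $s<a$. For this value of $\beta$ one has $s_0=a$.
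\end{rem}

The next theorem concerns the critical growth rate.

\begin{thm}\label{thm:crit} (Critical transport implies fractal spectral measures).\\
Assume (R2). Let $I$ be an open interval with $\bbE\mu(I)>0$, let $f=1$ on $I$, and let $p>0$. There is $c>0$, depending only on $d$, $p$, $\nu$, $I$ and the density of states measure $\bbE\mu$, such that
\begin{equation}\label{dimdrop}
\bbE\int_I\big(1-d_\mu(\lambda)\big)\,d\mu(\lambda)\ \ge\ c\,\limsup_{T\to\infty}\frac1{\log T}\int_1^T\frac{dt}{t+M_p(t)^{d/p}} .
\end{equation}
In particular, if $M_p(T)=O(T^{p/d})$, then with positive probability $\mu$ charges a subset of $I$ of Hausdorff dimension less than one.
\end{thm}

The last theorem needs no regularity of $\nu$.

\begin{thm}\label{thm:ac} (Extended states are transient).\\
Let $I$ be an open interval, let $f=1$ on $I$, and let $p>0$.
\begin{itemize}
\item[i)] If $H$ has absolutely continuous spectrum in $I$ with positive probability, then $M_p(T)/T^{p/d}\to\infty$ and
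\begin{equation}\label{polya}
\int_1^\infty M_p(T)^{-d/p}\,dT<\infty .
\end{equation}
\item[ii)] Suppose that $\bbE\mu(I)>0$ and that, for some $\alpha>1$,
$$
\bbE\,|\la\delta_0,\e^{-\ii tH}\psi\ra|^2\le C\,t^{-\alpha}\qquad(t>0).
$$
Then there is $c>0$ such that $M_p(T)\ge c\,T^{p\alpha/d}$ for all large $T$.
\end{itemize}
\end{thm}

\begin{rem}
Guarneri's bound sees only the continuity of the spectral measure, and so it stops at $\alpha=1$. Both parts of Theorem~\ref{thm:ac} fail without randomness. The free Laplacian on $\bbZ$ violates \eqref{polya}. Its return amplitude also decays faster than any power when $f$ is smooth and supported inside the band. The reality of $H$ matters as well. For instance, $-\ii\,d/dx+V$ on the line has absolutely continuous spectrum and unit speed for every bounded $V$.
\end{rem}

\section{Applications}\label{S3}

The first example spells out the theorems for the standard model. The second is an unconditional spectral result for singular potentials, and the third concerns correlated potentials.

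\medskip\noindent\textbf{Example 1: Discrete Anderson model}

Let $H_0$ be the discrete Laplacian, let $U=0$, and let $\nu$ be a uniform or Gaussian law of any width. Let $I$ be an open interval that meets the spectrum, and let $f\in C_0^\infty(\bbR)$ satisfy $0\le f\le1$ and $f=1$ on $I$. Then:
\begin{itemize}
\item If $\sd(\psi)<2/d$, the spectrum in $I$ is almost surely pure point. For $d\ge2$, the bound \eqref{dynloc} holds for all $s<(2-d\sd)/(1+\sd)$.
\item If $M_2(T)=O(T^{2/d})$, then with positive probability $\mu$ has a component of dimension less than one in $I$.
\item If $M_2(T)=O\big((T\log T)^{2/d}\big)$, the spectrum in $I$ is almost surely singular.
\end{itemize}
Theorem~\ref{thm:ac}.ii) also restricts the metallic phase. If $M_2(T)=O(T)$, the return probability is not $O(t^{-\alpha})$ for any $\alpha>d/2$. Thus the quantum particle cannot forget its starting point at a faster power rate than a classical diffusing particle. For the uniform law in $d=3$, at weak disorder and in a window near the lower band edge, a proof of $M_2(T)=O(T)$ is proposed in \cite{Gao}.

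\medskip\noindent\textbf{Example 2: Bernoulli chains with long-range hopping}

Let $d=1$ and $v^2:=\sum_nn^2h(n)^2<\infty$. This covers $h(n)=O(|n|^{-r})$ with $r>3/2$. Then \emph{$H$ has almost surely no absolutely continuous spectrum, for every non-degenerate law $\nu$ and every stationary background $U$.} For hopping of finite range such statements belong to Kotani theory \cite{KS}, which relies on transfer matrices. For power-law hopping, localization at all disorders is obtained in \cite{JS} by a proof that uses spectral averaging, which is not available for Bernoulli laws.

To prove the claim, put $|||A|||^2:=\bbE\|A\delta_0\|^2$ for a bounded covariant random operator $A$. Stationarity gives $|||A|||=|||A^*|||$. So this norm is invariant under multiplication by covariant unitaries on either side. For $H_k:=\e^{-\ii kX}H\e^{\ii kX}$, Duhamel's formula yields
$$
\Big(\bbE\sum_x|\e^{-\ii kx}-1|^2\,|\la\delta_x,\e^{-\ii tH}\delta_0\ra|^2\Big)^{1/2}
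=|||\e^{-\ii tH_k}-\e^{-\ii tH}|||\le|t|\;|||H_k-H|||\le|tk|\,v .
$$
Divide by $|k|$ and let $k\to0$. By Fatou's lemma, $M_2(T)=O(T^2)$ for $f\equiv1$. Hence \eqref{polya} fails, and Theorem~\ref{thm:ac}.i) with $I=\bbR$ gives the claim.

\medskip\noindent\textbf{Example 3: Correlated Gaussian potentials}

Let $W$ be a stationary Gaussian field on $\bbZ^d$ whose spectral measure dominates a positive multiple of Lebesgue measure. Then $W$ has the law of $U+V$, where $V$ is an i.i.d.\ Gaussian field and $U$ is an independent stationary Gaussian field. All three theorems therefore apply to $H_0+W$. The covariance of $W$ may change sign and need not decay.

\section{Proof of the main results}\label{S4}

Theorem~\ref{thm:sub} follows from Lemma~\ref{lem:split}, which bounds the amount by which the spectral measure splits at a given scale. Lemma~\ref{lem:tail} converts a moment of position into a radius for the Green function. Lemmas~\ref{lem:smooth} and \ref{lem:discrete} are the two lower bounds on fluctuations. Combined with Lemmas~\ref{lem:entropy} and \ref{lem:square} of the Appendix, they give Theorems~\ref{thm:crit} and \ref{thm:ac}.

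We first fix notation. Let $P(\cdot)$ be the spectral family of $H$, let $\Lambda_R:=\{|x|\le R\}$, and let $Q_R$ be the projection onto $\ell^2(\bbZ^d\setminus\Lambda_R)$. For $E\in\bbR$ and $\eta>0$ we write
$$
G=(H-E-\ii\eta)^{-1},\qquad G_{xy}=\la\delta_x,G\delta_y\ra,\qquad g_x=G_{xx},\qquad q_x=\Im g_x>0 .
$$
The argument is displayed only when it differs from $E+\ii\eta$. Since $H$ is real, $G_{xy}=G_{yx}$. Since $\Im G=\eta GG^*\ge0$,
\begin{equation}\label{ward}
\eta\sum_y|G_{xy}|^2=q_x,\qquad|\Im G_{xy}|\le\sqrt{q_xq_y},\qquad\int_\bbR q_x\,dE=\pi .
\end{equation}
The norm $\|G\delta_y\|$ decreases with $\eta$. So the resolvent identity gives, for $K\ge1$,
\begin{equation}\label{twoheights}
|G_{xy}-G_{xy}(E+\ii K\eta)|\le K\sqrt{q_xq_y}.
\end{equation}
If $w_y\ge0$ is jointly stationary with $H$, then shifting $y$ to the origin gives
\begin{equation}\label{transport}
\eta\sum_y\bbE\big(w_y|G_{0y}|^2\big)=\bbE(w_0q_0).
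\end{equation}
The letters $c,C$ denote positive constants that do not depend on the scale under consideration. The one result we take from the literature is the following.

\begin{prop}\label{minami} (Minami's estimate \cite{Mi,GV,BHS}).\\
Under (R1), for all $x\ne y$, $E\in\bbR$ and $\eta>0$,
$$
\bbE\big(q_xq_y-(\Im G_{xy})^2\big)\le\pi^2\|\rho\|_\infty^2 .
$$
\end{prop}

This holds on any finite box for an arbitrary self-adjoint background. We apply it conditionally on $U$, and pass to $\bbZ^d$ by strong resolvent convergence.

\medskip
Let $u$ be uniformly distributed on $[0,1)$ and independent of $H$. Until the end of the proof of Theorem~\ref{thm:sub}, $\bbE$ includes the average over $u$. For $k\ge0$, let $\cD_k$ be the partition of $\bbR$ into the intervals $[u+j2^{-k},u+(j+1)2^{-k})$, $j\in\bbZ$. Each $\Delta\in\cD_k$ has two halves $\Delta_1,\Delta_2\in\cD_{k+1}$. With $\mu_\psi:=f^2\mu$ we put
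$$
\tau_k(R):=\sum_{\Delta\in\cD_k}\|Q_RP(\Delta)\psi\|^2,\qquad
\eps_k:=\sum_{\Delta\in\cD_k}\min\{\mu_\psi(\Delta_1),\mu_\psi(\Delta_2)\}.
$$

\begin{lem}\label{lem:split}
Assume the hypotheses of Theorem~\ref{thm:sub}, with $\beta p<1$. Then, for $k\ge0$ and $R\ge1$,
$$
\bbE\,\tau_k(R)\le C\,2^{\beta pk}R^{-p},\qquad\bbE\,\eps_k\le C\,2^{-\kappa k},\qquad\text{where }\ \kappa:=\frac{p(1-\beta d)}{d+p}.
$$
\end{lem}

\begin{proof}
Let $\eta=2^{-k}$. By Plancherel's theorem, the average of $\tau_k(R)$ over $u$ equals
$$
\frac1\eta\int_\bbR\|Q_RP([a,a+\eta))\psi\|^2\,da=\int_\bbR\frac{2\sin^2(\eta t/2)}{\pi\eta t^2}\,\|Q_R\e^{-\ii tH}\psi\|^2\,dt .
$$
The last norm is even in $t$, because $H$ and $\psi$ are real. The kernel is at most
$$
\frac{C\eta}{1+\eta^2t^2}\le C\sum_{j\ge0}2^{-j}\,\frac{2}{2^{k+j}}\,\e^{-2|t|/2^{k+j}} .
$$
Hence $\bbE\tau_k(R)\le CR^{-p}\sum_j2^{-j}M_p(2^{k+j})$, which gives the first bound.

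Now fix $\Delta\in\cD_k$ such that $v_i:=P(\Delta_i)\psi\neq0$ for $i=1,2$. The vectors $e_i:=v_i/\|v_i\|$ are orthonormal. Let $\Pi\le P(\Delta)$ be the projection onto their span, and choose a unit vector $e$ in this span with $e(0)=0$. Write $\det_yA$ for the determinant of the restriction of $A$ to $\ell^2(\{0,y\})$. Then
$$
\det\nolimits_yP(\Delta)\ge\det\nolimits_y\Pi=\Pi_{00}\,|e(y)|^2\qquad(y\ne0).
$$
Since $0\le f\le1$, we have $v_1(0)=\int_{\Delta_1}f\,d\mu\ge\|v_1\|^2$. Therefore $\Pi_{00}\ge|e_1(0)|^2\ge\|v_1\|^2$. Also $\|Q_Re\|^2\le\|Q_Re_1\|^2+\|Q_Re_2\|^2$. We split $1=\|e\|^2$ into the parts inside and outside $\Lambda_R$, and multiply by $\min_i\|v_i\|^2$. This gives
$$
\min_{i}\mu_\psi(\Delta_i)\le\sum_{0<|y|\le R}\det\nolimits_yP(\Delta)+\|Q_Rv_1\|^2+\|Q_Rv_2\|^2 .
$$
The inequality is trivial if some $v_i$ vanishes.

For $E\in\Delta$ one has $P(\Delta)\le2\eta\Im G$. So, for fixed $u$, Proposition~\ref{minami} bounds the expectation of each determinant by $C\eta^2$. At most $C/\eta$ intervals $\Delta$ meet the support of $f$. Thus
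$$
\bbE\,\eps_k\le C\,2^{-k}R^d+\bbE\,\tau_{k+1}(R),
$$
and the choice $R=2^{k(1+\beta p)/(d+p)}$ gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
By H\"older's inequality, $M_{p'}\le M_p^{p'/p}$ for $p'<p$. So \eqref{slow} persists when $p$ is lowered, and we may assume $\beta p<1$.

Start from $\Delta\in\cD_k$ and pass repeatedly to a half of larger $\mu_\psi$-measure. The intervals shrink to a point $E_\Delta\in\overline\Delta$, and the discarded halves cover $\Delta\setminus\{E_\Delta\}$. Hence
\begin{equation}\label{rk}
r_k:=\sum_{\Delta\in\cD_k}\mu_\psi(\Delta\setminus\{E_\Delta\})\le\sum_{j\ge k}\eps_j,\qquad\bbE\,r_k\le C\,2^{-\kappa k}.
\end{equation}
The continuous part of $\mu_\psi$ has mass at most $r_k$ for every $k$, so it vanishes almost surely. By stationarity the same holds for all vectors $f(H)\delta_x$. This proves the first assertion.

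For the second, fix $R\ge1$ and $k\ge0$. For $1\le T\le2^k$, the Ces\`aro mean up to time $T$ is at most a constant times the sum of the exponential time averages at the times $2^j$, $0\le j\le k$. Therefore
$$
\bbE\sup_{1\le T\le2^k}\la\la Q_R\ra\ra_{T,\psi}\le C\,2^{\beta pk}R^{-p}.
$$
For $T\ge2^k$ we use that, for all $t$,
$$
\Big\|\e^{-\ii tH}\psi-\sum_{\Delta\in\cD_k}\e^{-\ii tE_\Delta}P(\Delta)\psi\Big\|^2\le4r_k .
$$
The indicator function of $[0,T]$ is at most $C\sin^2(t/2T)/(t/2T)^2$. The Fourier transform of this majorant is bounded by $CT$ and supported in $[-1/T,1/T]$. At most five of the points $E_{\Delta'}$ lie within distance $1/T$ of a given $E_\Delta$. Expanding the square, we get
$$
\frac1T\int_0^T\Big\|\sum_{\Delta\in\cD_k}\e^{-\ii tE_\Delta}Q_RP(\Delta)\psi\Big\|^2dt\le C\,\tau_k(R).
$$
Together with Lemma~\ref{lem:split} and \eqref{rk}, these estimates give
$$
\bbE\sup_{T\ge1}\la\la Q_R\ra\ra_{T,\psi}\le C\big(2^{\beta pk}R^{-p}+2^{-\kappa k}\big).
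$$
Choose $2^k$ comparable to $R^{p/(\kappa+\beta p)}$. The right-hand side is then at most $CR^{-s_0}$, because $p\kappa/(\kappa+\beta p)=s_0$. Summation over dyadic $R$ yields \eqref{dynloc}.
\end{proof}

From now on $f=1$ on $I$, and $J\subset I$ is a compact interval. We define
$$
\vartheta(\eta):=\big(1+\eta\,M_p(1/\eta)^{d/p}\big)^{-1}.
$$
This plays the role of the inverse Thouless number. The lower bounds below are trivial when $\vartheta(\eta)=0$, so we assume $M_p(1/\eta)<\infty$. For random functions of $E$ we write $\|\Phi\|_J^2:=\int_J\bbE|\Phi|^2\,dE$.

\begin{lem}\label{lem:tail}
Given $m>0$, for all small $\eta$ there is $R\ge1$ such that
\begin{equation}\label{tail}
\eta\int_J\sum_{|y|>R}\bbE|G_{0y}|^2\,dE\le m,\qquad\frac1{1+\eta|\Lambda_R|}\ge c\,\vartheta(\eta),
\end{equation}
where $c>0$ depends only on $m$, $p$ and $d$.
\end{lem}

\begin{proof}
For $E\in J$ one has $\|G\delta_0-G\psi\|\le C_J$. By Plancherel's theorem,
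$$
\frac\eta\pi\int_\bbR\|Q_RG\psi\|^2\,dE=2\eta\int_0^\infty\e^{-2\eta t}\|Q_R\e^{-\ii tH}\psi\|^2\,dt .
$$
So the first expression in \eqref{tail} is at most $2\pi R^{-p}M_p(1/\eta)+C\eta$. It suffices to take $R=1+(4\pi M_p(1/\eta)/m)^{1/p}$.
\end{proof}

Both fluctuation bounds use a truncated version of $\bar w^2$. For $0<\theta\le1$ and $w\in\bbC$ put
$$
\vp(w):=\frac{\theta\,\bar w^2}{\theta+|w|^2}.
$$
The number $w^2\vp(w)$ is real and non-negative, and
\begin{equation}\label{phi}
|\vp(w)|\le\min\{\theta,\sqrt\theta\,|w|\},\qquad\operatorname{Lip}\vp\le C\sqrt\theta,\qquad w^2\vp(w)\ge\theta|w|^2-\theta^2 .
\end{equation}

\begin{lem}\label{lem:smooth}
Assume (R2), and suppose that the interior $J^\circ$ of $J$ has $\bbE\mu(J^\circ)>0$. There are $K>1$ and $c>0$ such that, for all small $\eta$,
$$
\int_J\bbE\,\frac{|g_0-g_0(E+\ii K\eta)|^2}{q_0}\,dE\ \ge\ c\,\vartheta(\eta).
$$
\end{lem}

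\begin{proof}
We first choose the parameters. Let $7m:=\pi\,\bbE\mu(J^\circ)$. By Fatou's lemma, $\int_J\bbE q_0\,dE\ge6m$ for small $\eta$. By (R2) there is $a\in C_0^\infty(\{\rho>0\})$ with $0\le a\le\rho$ and $\pi(1-\int a)\le m$. The density $\rho$ is bounded below on the support of $a$. Put $w_y:=a(V_y)/\rho(V_y)\in[0,1]$, and take $R$ from Lemma~\ref{lem:tail}. By \eqref{ward} and \eqref{transport},
\begin{equation}\label{mass1}
\eta\int_J\sum_{y\in\Lambda_R}\bbE\big(w_y|G_{0y}|^2\big)\,dE\ge4m .
\end{equation}
By Proposition~\ref{minami} and \eqref{ward},
\begin{equation}\label{count}
\eta\int_J\sum_{y\in\Lambda_R}\bbE(q_0q_y)\,dE\le\pi^2\|\rho\|_\infty^2|J|\,\eta|\Lambda_R|+\pi .
\end{equation}
Let $\theta:=c_0/(1+\eta|\Lambda_R|)$, with $c_0\le1$ so small that $\theta$ times the right-hand side of \eqref{count} is at most $m$. Fix $K\ge\pi/m$, and let a tilde denote evaluation at $E+\ii K\eta$.

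Set $\gamma_{xy}:=G_{xy}/\sqrt{q_xq_y}$ and $\partial_y:=\partial/\partial V_y$, and define
$$
\Phi:=\frac{g_0-\tilde g_0}{\sqrt{q_0}},\qquad\xi_y:=\eta\sqrt{q_0}\,\vp(\gamma_{0y}),\qquad
\Xi:=\sum_{y\in\Lambda_R}\frac{\partial_y\big(a(V_y)\,\xi_y\big)}{\rho(V_y)} .
$$

\emph{Step 1: $\Phi$ is correlated with $\Xi$.} Integration by parts gives $\bbE(\Phi\Xi)=-\sum_{y\in\Lambda_R}\bbE(w_y\xi_y\partial_y\Phi)$. Since $\partial_zG_{xy}=-G_{xz}G_{zy}$,
$$
-\xi_y\,\partial_y\Phi=\eta\,\vp(\gamma_{0y})\Big(G_{0y}^2-\tilde G_{0y}^2+\frac{\Phi\,\partial_yq_0}{2\sqrt{q_0}}\Big),\qquad|\partial_yq_0|\le|G_{0y}|^2 .
$$
By \eqref{phi}, $\vp(\gamma_{0y})G_{0y}^2\ge\theta|G_{0y}|^2-\theta^2q_0q_y$. By \eqref{ward}, the moduli of the other two terms sum over $y$ to at most $\theta\tilde q_0/K+\theta|\Phi|\sqrt{q_0}/2$. With \eqref{mass1} and \eqref{count} we obtain
\begin{equation}\label{signal1}
\Re\int_J\bbE(\Phi\Xi)\,dE\ge2m\theta-\theta\|\Phi\|_J .
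\end{equation}

\emph{Step 2: the norm of $\Xi$.} The second relation in \eqref{ward} gives
$$
|\partial_z\log q_x|=\frac{2\,|\Re G_{xz}|\,|\Im G_{xz}|}{q_x}\le2q_z|\gamma_{xz}| .
$$
It follows that $|\partial_z\gamma_{0y}|\le q_z\Gamma_{yz}$, where
$$
\Gamma_{yz}=\Gamma_{zy}:=|\gamma_{0z}\gamma_{zy}|+|\gamma_{0y}\gamma_{yz}|+|\gamma_{0y}\gamma_{0z}| .
$$
By \eqref{phi}, $|\partial_z\xi_y|\le C\sqrt{\theta q_0}\;\eta q_z\Gamma_{yz}$. The first relation in \eqref{ward} reads $\sum_z\eta q_z|\gamma_{xz}|^2=1$. Applying it twice to each term of $\Gamma_{yz}$, we find that in every realization
\begin{equation}\label{cross1}
\sum_{y,z}|\partial_z\xi_y|\,|\partial_y\xi_z|\le C\theta q_0\sum_{y,z}(\eta q_y)(\eta q_z)\Gamma_{yz}^2\le9C\theta q_0 .
\end{equation}
This sum includes $y=z$, so all the terms of $\Xi$ are bounded. For $y\ne z$, two integrations by parts in the variables $V_y,V_z$ give
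$$
\bbE\left(\frac{\partial_y(a(V_y)\xi_y)}{\rho(V_y)}\,\frac{\partial_z(a(V_z)\bar\xi_z)}{\rho(V_z)}\right)=\bbE\big(w_yw_z\,\partial_z\xi_y\,\partial_y\bar\xi_z\big).
$$
The diagonal terms of $\bbE|\Xi|^2$ are at most $C\,\bbE|\xi_y|^2+2\,\bbE|\partial_y\xi_y|^2$. For $\eta\le1$ we have $\sum_{y\in\Lambda_R}|\xi_y|^2\le\eta^2\theta^2|\Lambda_R|\,q_0\le\theta q_0$. With \eqref{cross1} this shows that $\|\Xi\|_J^2\le C\theta$.

Now \eqref{signal1} yields $2m\theta\le\|\Phi\|_J(\|\Xi\|_J+\theta)\le C\sqrt\theta\,\|\Phi\|_J$. Since $\theta\ge c\,\vartheta(\eta)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Choose $J\subset I$ with $\bbE\mu(J^\circ)>0$. For $\eta\le s\le K\eta$ one has $q_0(E+\ii s)\le Kq_0$. So the Cauchy--Schwarz inequality gives
$$
\frac{|g_0-g_0(E+\ii K\eta)|^2}{q_0}\le K\log K\int_\eta^{K\eta}\frac{|g_0'(E+\ii s)|^2}{q_0(E+\ii s)}\,s\,ds .
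$$
We insert this in Lemma~\ref{lem:smooth} and integrate against $d\eta/\eta$ from $1/T$ to a small fixed $\eta_0\le1/K$. Lemma~\ref{lem:entropy} then gives
$$
\int_{1/\eta_0}^T\frac{dt}{t+M_p(t)^{d/p}}\le C+C\,\bbE\int_I\log^+q_0\Big(\lambda+\frac{\ii}{2T}\Big)\,d\mu(\lambda).
$$
The ratio $\log^+q_0(\lambda+\ii\eta)/\log(1/\eta)$ lies in $[0,1]$. If $0\le\alpha<\min\{1,d_\mu(\lambda)\}$, then $q_0(\lambda+\ii\eta)=O(\eta^{\alpha-1})$. Hence the upper limit of the ratio as $\eta\downarrow0$ is at most $1-d_\mu(\lambda)$ for $\mu$-almost every $\lambda$. Dividing by $\log T$ and applying the reverse Fatou lemma proves \eqref{dimdrop}.
\end{proof}

For a general law $\nu$ we replace derivatives by differences. Let $V'$ be a copy of $V$, independent of $(U,V)$. The operator $H$ does not depend on $V'$. For $A,B\ge1$ put
$$
\lambda_y:=V_y'-V_y,\qquad e_y:=\one\{A^{-1}\le|\lambda_y|\le A\},\qquad\cK_A:=\{w\in\bbC:|w|\le A,\ \Im w\ge A^{-1}\},
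$$
and define the event
$$
\cG_y:=\{e_y=1,\ g_0\in\cK_A,\ g_y\in\cK_A,\ |G_{0y}|\le B\}.
$$

\begin{lem}\label{lem:mass}
Suppose that $\bbE\mu_{\rm ac}(J)>0$. There are $A,B\ge1$ and $m>0$ such that, for all small $\eta$,
$$
\eta\int_J\sum_y\bbE\big(\one_{\cG_y}|G_{0y}|^2\big)\,dE\ge4m .
$$
\end{lem}

\begin{proof}
Split $G=G^{\rm a}+G^{\rm s}$ and $q_0=q^{\rm a}+q^{\rm s}$ according to the absolutely continuous and singular subspaces of $H$. The first identity in \eqref{ward}, and \eqref{transport}, hold for each part. With $n_x:=\one\{g_x\in\cK_A\}$ we have
$$
e_yn_0n_y|G_{0y}|^2\ge\tfrac12\big(e_y-(1-n_0)-(1-n_y)\big)|G^{\rm a}_{0y}|^2-n_0|G^{\rm s}_{0y}|^2 .
$$
Consequently,
\begin{equation}\label{mass2}
\eta\sum_y\bbE\big(e_yn_0n_y|G_{0y}|^2\big)\ge\tfrac12\bbE(e_0q^{\rm a})-\bbE\big((1-n_0)q^{\rm a}\big)-\bbE(n_0q^{\rm s}).
\end{equation}
As $\eta\downarrow0$, the function $g_0$ converges $dE\otimes\bbP$-almost everywhere to a finite limit $g^+$. Moreover, $q^{\rm a}\to q^+:=\Im g^+$ in $L^1(dE\otimes\bbP)$, while $n_0q^{\rm s}\le A$ tends to zero almost everywhere. So the lower limit of the integral of \eqref{mass2} over $J$ is at least
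$$
\int_J\Big(\tfrac12\bbE(e_0q^+)-\bbE\big(q^+\one\{g^+\notin\cK_A^\circ\}\big)\Big)\,dE .
$$
As $A\to\infty$, this tends to $\frac\pi2\,\bbE\big((1-\nu(\{V_0\}))\,\mu_{\rm ac}(J)\big)$. The limit is positive because $\nu$ is not a point mass. We fix $A$ and $m>0$ such that the left-hand side of \eqref{mass2} has integral at least $5m$ over $J$ for all small $\eta$.

It remains to remove the large entries. Let $K_1\ge\max\{1,4\pi/m\}$ and $B:=2K_1A$. If $n_0n_y=1$ and $|G_{0y}|>B$, then \eqref{twoheights} gives $|G_{0y}|\le2|G_{0y}(E+\ii K_1\eta)|$. By \eqref{ward}, these entries contribute at most $4\pi/K_1\le m$.
\end{proof}

\begin{lem}\label{lem:discrete}
Suppose that $\bbE\mu_{\rm ac}(J)>0$, and let $n\ge1$ be an integer. There are $K,A'\ge1$ and $c>0$ such that the difference
$$
F:=\sum_{j=0}^n(-1)^j\binom nj\,g_0\big(E+\ii\eta+\ii jK\eta\big)
$$
satisfies, for all small $\eta$,
$$
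\big\|F\,\one\{|g_0|\le A'\}\big\|_J^2\ \ge\ c\,\vartheta(\eta).
$$
\end{lem}

\begin{proof}
Take $A,B,m$ from Lemma~\ref{lem:mass} and $R$ from Lemma~\ref{lem:tail}. Let $\theta:=c_0/(1+\eta|\Lambda_R|)$ with $c_0:=\min\{1,m/|J|\}$.

Let $S_z$ be the map that exchanges $V_z$ and $V_z'$, and put $\nabla_zY:=Y-Y\circ S_z$. The $S_z$ are commuting, measure-preserving involutions, and they leave every $e_y$ unchanged. So the $\nabla_z$ are commuting self-adjoint operators on $L^2(\bbP)$. For $\lambda_z\ne0$, the rank-one perturbation formula gives
\begin{equation}\label{rankone}
\nabla_zG_{xy}=\lambda_zG_{xz}\,(G_{zy}\circ S_z)=t_zG_{xz}G_{zy},\qquad t_z:=\frac1{\lambda_z^{-1}+g_z},\qquad|t_z|\le\frac1{q_z}.
\end{equation}
Using \eqref{ward} with the first and the second expression respectively, we get
\begin{equation}\label{influence}
\bbE\sum_ze_z|\nabla_zg_0|\le\frac A\eta\,\bbE q_0,\qquad\qquad\sum_y|\nabla_zG_{0y}|^2\le\frac{|\nabla_zg_0|}\eta .
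\end{equation}

Let $\chi,\chi_B:\bbC\to[0,1]$ be Lipschitz functions such that $\chi=1$ on $\cK_A$, $\chi=0$ outside $\cK_{2A}$, $\chi_B(w)=1$ for $|w|\le B$, and $\chi_B(w)=0$ for $|w|\ge2B$. The function $\vp_B:=\vp\chi_B$ obeys the first two bounds in \eqref{phi}. Define
$$
b_y:=e_y\,(\lambda_y^{-1}+g_y)\,\chi(g_0)\chi(g_y),\qquad\xi_y:=\eta\,b_y\,\vp_B(G_{0y}),\qquad\Xi:=\sum_{y\in\Lambda_R}\nabla_y\xi_y ,
$$
with $b_y=0$ when $e_y=0$. Note that $|b_y|\le3Ae_y$. If $\xi_y\ne0$, then by \eqref{rankone} both $|g_0|$ and $|g_0\circ S_y|$ are at most $A':=2A+8AB^2$. Hence
\begin{equation}\label{support}
\Xi=0\qquad\text{on }\{|g_0|>A'\}.
\end{equation}

\emph{Step 1: $F$ is correlated with $\Xi$.} We have $\bbE(F\Xi)=\sum_{y\in\Lambda_R}\bbE(\xi_y\nabla_yF)$. For the term $j=0$ of $F$, \eqref{rankone} and \eqref{phi} give
$$
\xi_y\nabla_yg_0=\eta\,e_y\chi(g_0)\chi(g_y)\,G_{0y}^2\vp_B(G_{0y})\ge\eta\theta\,\one_{\cG_y}|G_{0y}|^2-\eta\theta^2 .
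$$
After summing over $\Lambda_R$, averaging and integrating over $J$, this contributes at least $(4m-m-m)\theta$. For the terms $j\ge1$ we use $|\xi_y|\le3A\eta\theta e_y$, together with the first bound of \eqref{influence} at heights larger than $K\eta$. Their total contribution has modulus at most $3\cdot2^n\pi A^2\theta/K$. We fix $K$ so large that this is at most $m\theta$. Then
\begin{equation}\label{signal2}
\Re\int_J\bbE(F\Xi)\,dE\ge m\theta .
\end{equation}

\emph{Step 2: the norm of $\Xi$.} Since the $\nabla_z$ commute and are self-adjoint, and since $\xi_y=e_y\xi_y$,
$$
\bbE|\Xi|^2=\sum_{y,z\in\Lambda_R}\bbE\big(e_z\nabla_z\xi_y\cdot e_y\nabla_y\bar\xi_z\big)\le\sum_{y,z}\bbE\big(e_z|\nabla_z\xi_y|^2\big).
$$
The terms with $y=z$ sum to at most $4\sum_y\bbE|\xi_y|^2\le C\eta\theta\,\bbE q_0$.

Let $y\ne z$. Then $S_z$ does not change $\lambda_y$, and $b_y$ is a bounded Lipschitz function of $(g_0,g_y)$, uniformly in $\lambda_y$. Therefore $|\nabla_zb_y|^2\le C(|\nabla_zg_0|+|\nabla_zg_y|)$. If $b_y$ and $b_y\circ S_z$ both vanish, so does $\nabla_z\xi_y$. Otherwise we apply the product rule in such a way that $\vp_B$ is evaluated in a configuration where $b_y\ne0$. This gives
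$$
|\nabla_z\xi_y|^2\le C\eta^2\theta\,\big(|\nabla_zG_{0y}|^2+Y_{yz}+Y_{yz}\circ S_z\big),
$$
where
$$
Y_{yz}:=|G_{0y}|^2\,\big(\one\{q_0\le2A\}\,|\nabla_zg_0|+\one\{q_y\le2A\}\,|\nabla_zg_y|\big).
$$
By \eqref{influence}, $\sum_{y,z}\bbE(e_z|\nabla_zG_{0y}|^2)\le A\eta^{-2}\bbE q_0$. We sum the first part of $Y_{yz}$ over $y$ by \eqref{ward}. For the second part we use \eqref{transport} with $w_y=\one\{q_y\le2A\}\sum_ze_z|\nabla_zg_y|$. With \eqref{influence} again, this gives $\sum_{y,z}\bbE(e_zY_{yz})\le4A^2\eta^{-2}\bbE q_0$. The terms $e_zY_{yz}\circ S_z$ have the same expectations. Thus $\|\Xi\|_J^2\le C\theta$.

The lemma now follows from \eqref{support}, \eqref{signal2} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ac}]
i) By stationarity, the hypothesis implies $\bbE\mu_{\rm ac}(J)>0$ for some compact interval $J\subset I$. Lemma~\ref{lem:discrete} with $n=1$ and Lemma~\ref{lem:square} show that $\vartheta(\eta)/\eta$ is integrable near zero. In other words,
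\begin{equation}\label{almost}
\int_1^\infty\frac{dt}{t+M_p(t)^{d/p}}<\infty .
\end{equation}
By the definition of $M_p$, we have $M_p(t)\le2M_p(T)$ for $T/2\le t\le T$. So the part of \eqref{almost} over $[T/2,T]$ is at least $cT/(T+M_p(T)^{d/p})$. This part tends to zero, and hence $M_p(T)^{d/p}/T\to\infty$. Now \eqref{almost} implies \eqref{polya}.

ii) The amplitude $\phi(t):=\la\delta_0,\e^{-\ii tH}\psi\ra$ is the Fourier transform of $f\mu$. By hypothesis it is almost surely square integrable. So $\mu$ is absolutely continuous on $I$, and Lemma~\ref{lem:discrete} applies to some $J\subset I$. Choose $n$ with $2n>\alpha$, and write
$$
g_0(z)=\ii\int_0^\infty\e^{\ii zt}\phi(t)\,dt+\int_{\bbR\setminus I}\frac{1-f(\lambda)}{\lambda-z}\,d\mu(\lambda).
$$
The second term is analytic and uniformly bounded in a complex neighbourhood of $J$. So its contribution to $F$ is $O(\eta^n)$. Plancherel's theorem for the first term gives
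$$
c\,\vartheta(\eta)\le\|F\|_J^2\le4\pi\int_0^\infty\bbE|\phi(t)|^2\,\e^{-2\eta t}\big(1-\e^{-K\eta t}\big)^{2n}dt+C\eta^{2n}\le C\eta^{\alpha-1}.
$$
With $T=1/\eta$ this reads $T+M_p(T)^{d/p}\ge cT^\alpha$. Since $\alpha>1$, the claim follows.
\end{proof}

\appendix
\section{Appendix}

The two lemmas below are standard consequences of Green's formula and of Plancherel's theorem. We include their short proofs. Let $\mu$ be any probability measure on $\bbR$, and let $g(z):=\int(\lambda-z)^{-1}d\mu(\lambda)$ and $q:=\Im g$. The constants do not depend on $\mu$.

\begin{lem}\label{lem:entropy} (Entropy estimate).\\
Let $J$ be a compact subinterval of the open interval $I$. For $0<\eta<1/2$,
$$
\int_{2\eta}^1\int_J\frac{|g'(E+\ii s)|^2}{q(E+\ii s)}\,dE\;s\,ds\le2\pi\int_I\log^+q(\lambda+\ii\eta)\,d\mu(\lambda)+C .
$$
\end{lem}

\begin{proof}
Take $\zeta\in C_0^\infty(I)$ with $0\le\zeta\le1$ and $\zeta=1$ on $J$, and put
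$$
L(s):=\int\zeta(E)\,(q\log q)(E+\ii s)\,dE .
$$
Since $q$ is harmonic, the Laplacian of $q\log q$ equals $|g'|^2/q$. Therefore
$$
L''(s)=\int\zeta\,\frac{|g'|^2}q\,dE-\int\zeta''\,q\log q\,dE .
$$
We have $q\le1/s$, $\int q\,dE=\pi$ and $|g'|\le q/s$. So the last integral is $O(1+\log(1/s))$ for $s\le1$, and $L(1)$ and $L'(1)$ are bounded. By Taylor's formula, $\int_\eta^1(s-\eta)L''(s)\,ds=L(\eta)+O(1)$. Hence the left-hand side of the lemma is at most $2L(\eta)+C$.

To bound $L(\eta)$, write
$$
L(\eta)=\int d\mu(\lambda)\int\frac{\eta\,\zeta(E)}{(E-\lambda)^2+\eta^2}\,\log q(E+\ii\eta)\,dE
$$
and use $q(E+\ii\eta)\le2\big(1+(E-\lambda)^2/\eta^2\big)\,q(\lambda+\ii\eta)$. For $\lambda\in I$ the inner integral is at most $\pi\log^+q(\lambda+\ii\eta)+C$. For $\lambda\notin I$ it is at most $C\eta\log(1/\eta)$.
\end{proof}

\begin{lem}\label{lem:square} (Square function estimate).\\
For all $K,A'\ge1$,
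$$
\int_0^\infty\int_\bbR|g(E+\ii\eta)-g(E+\ii K\eta)|^2\,\one\{|g(E+\ii\eta)|\le A'\}\,dE\,\frac{d\eta}\eta\le C(K,A').
$$
\end{lem}

\begin{proof}
The function $k:=g/(1-\ii g)$ is analytic in the upper half-plane. It satisfies $|k|^2\le\Im k$, and $\ii y\,k(\ii y)\to-1$ as $y\to\infty$. So $k$ is the Borel transform of a probability measure, and it lies in the Hardy space $H^2$ with $\|k\|^2\le\pi$. The theorems of Paley--Wiener and Plancherel give
$$
\int_0^\infty\int_\bbR|k(E+\ii\eta)-k(E+\ii K\eta)|^2\,dE\,\frac{d\eta}\eta=\|k\|^2\int_0^\infty(\e^{-s}-\e^{-Ks})^2\,\frac{ds}s .
$$
Finally,
$$
g(z)-g(z')=\big(k(z)-k(z')\big)\big(1-\ii g(z)\big)\big(1-\ii g(z')\big).
$$
If $|g(E+\ii\eta)|\le A'$, then $|g(E+\ii K\eta)|\le(K+1)A'$, as in \eqref{twoheights}. So the last two factors are bounded on the domain of integration.
\end{proof}

\end{document}
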